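\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\core}{core}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Maximum gradient embeddings into spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a connected weighted graph with $n$ vertices. We construct a
random spanning tree $T$ of $G$ such that for every vertex $x$ and every
$1\le k\le n$,
$$
\Pr\left[\max_{y\ne x}\frac{d_T(x,y)}{d_G(x,y)}\le Ck\right]\ge
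\left(\frac kn\right)^{1/k},
$$
with $C$ an absolute constant. The same bound holds for an ultrametric that
dominates $d_T$, and it is optimal for every $k$, up to the value of $C$. In
particular the maximum has expectation $O((\log n)^2)$, so the maximum
gradient embedding theorem of Mendel and Naor holds for spanning trees with no
asymptotic loss. The result also removes the factor $\log\log n$ from the
Ramsey spanning trees of Abraham, Chechik, Elkin, Filtser and Neiman.
\end{abstract}

\section{Introduction}

A standard way to solve a problem on a finite metric space is to replace the
space by a random tree in which no distance shrinks and few distances grow by
much. When the metric comes from a network, one would like the tree to be a
spanning tree of that network, so that its paths can actually be used. This
requirement is much harder to meet, and it has usually come at the price of
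weaker bounds. Here we show that there is no such price when faithfulness is
measured by the worst stretch seen from a given point.

For a mapping $f:X\to Y$ between metric spaces, the {\em maximum gradient} of
$f$ at $x\in X$ is
$$
|\nabla f(x)|_\infty=\sup_{y\in X\setminus\{x\}}
\frac{d_Y(f(x),f(y))}{d_X(x,y)}.
$$
Three guarantees are known for random non-contractive embeddings $f$ of an
$n$-point metric space into ultrametrics. Fakcharoenphol, Rao and
Talwar~\cite{FRT}, sharpening work of Bartal~\cite{Bar}, obtained expected
stretch $O(\log n)$ for each pair of points. Mendel and Naor~\cite{MN07}
showed that, for $k\ge1$, each point can be given maximum gradient $O(k)$ with
probability at least $n^{-1/k}$. The main theorem of their paper~\cite{MN10}
gives
\begin{equation}\label{eq:MN}
\max_{x\in X}\ \E\left[|\nabla f(x)|_\infty\right]=O\left((\log n)^2\right),
\end{equation}
and shows that on diamond graphs this cannot be improved, even if arbitrary
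trees are allowed as targets.

For spanning trees, the logarithmic bound on expected stretch was conjectured
by Alon, Karp, Peleg and West~\cite{AKPW}. A sequence of
works~\cite{EEST,ABN08,AN} reached $O(\log n\log\log n)$, and
Hajiaghayi~\cite{Haj} recently proved the conjecture. His theorem concerns one
pair of vertices at a time. For the maximum gradient, the best result that we
know of is due to Abraham, Chechik, Elkin, Filtser and Neiman~\cite{ACEFN}:
for each $k$ there is a spanning tree in which $n^{1-1/k}$ vertices have
maximum gradient $O(k\log\log n)$. They suggested that $O(k)$ might be
attainable. Elkin and Shabat~\cite{ES} removed the factor $\log\log n$ for the
weaker notion of almost-Ramsey covers, in which a vertex may use a different
tree at each distance scale.

Our main result gives all three guarantees for a single random spanning tree,
with the optimal bound on every quantile of the maximum gradient. Throughout,
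$G=(V,E)$ is a connected graph with $n\ge2$ vertices and edge lengths
$w:E\to(0,\infty)$. Spanning trees inherit these lengths, and logarithms are
natural.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. For every $G$
there are a random spanning tree $T$ and a random ultrametric $\rho$ on $V$,
with $d_G\le d_T\le\rho$, such that the identity $f:(V,d_G)\to(V,\rho)$
satisfies
\begin{equation}\label{eq:tail}
\Pr\left[|\nabla f(x)|_\infty\le Ck\right]\ge\left(\frac kn\right)^{1/k}
\end{equation}
for all $x\in V$ and all real $k\in[1,n]$. Moreover, for all $x,y\in V$,
\begin{equation}\label{eq:means}
\E\left[|\nabla f(x)|_\infty\right]\le C(\log n)^2
\qquad\text{and}\qquad
\E\left[\rho(x,y)\right]\le C\log n\cdot d_G(x,y).
\end{equation}

Conversely, let $G$ be the unweighted path on $n$ vertices. Then for every
random ultrametric $\rho\ge d_G$ and every $k\in[1,n]$ there is a vertex $x$
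with
\begin{equation}\label{eq:lower}
\Pr\left[|\nabla f(x)|_\infty\le \frac k{16}\right]\le
\left(\frac k{2n}\right)^{1/k}.
\end{equation}
\end{theorem}

Since $d_T\le\rho$, the upper bounds hold for $T$ as well. Taking $G$ to be
the complete graph on a metric space recovers~\eqref{eq:MN}. For
$k=n^{1-o(1)}$, inequality~\eqref{eq:tail} improves the tail bounds
of~\cite{MN07,MN10} even in that case. For $d_T$, the second bound
in~\eqref{eq:means} is Hajiaghayi's theorem. We include it to show that one
distribution has all of these properties.

The lower bound~\eqref{eq:lower} follows an argument of Bartal, Bollob\'as and
Mendel~\cite{BBM}, and is proved in Section~\ref{sec:lower}. Bounds of the
same order are known when the target is an arbitrary tree. See~\cite{BLMN} for
$k=o(\log n)$. For larger $k$, Filtser and Zuzic~\cite[Theorem~4]{FZ} show
that distortion $\Omega(\e^{-1}\log(\e n))$ may be necessary when only $\e n$
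points are exempted.

The upper bound is proved in Section~\ref{sec:upper}. The proof is
self-contained, but it builds on several earlier ideas. We carve the graph
into the {\em petals} of Abraham and Neiman~\cite{AN}, and we use their device
of halving lengths along one path. Truncated exponential radii go back
to~\cite{Bar}, with locally chosen rates in~\cite{ABN11}, and the telescoping
of volume ratios comes from~\cite{FRT,MN07}. The closest construction
is~\cite{Haj}. There, as here, vertices compete to be the next petal's target,
each at its own scale and with a rate set by the mass of a small ball. The
observation that two balls of large mass must meet is also used there to
remove an additive constant.

Three further ingredients lead to~\eqref{eq:tail}. First, our target minimizes
its rate divided by the cube of its distance from the root. The risk that a
thin petal poses to a distant vertex is then paid for by the drop of one
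potential attached to that vertex. Second, all rates are raised by a common
random amount. This gives each ball a chance to meet no petal thinner than
itself, which is needed when $k$ is small. Third, we never cut an edge that is
short compared with the {\em local} volume. This refines the usual contraction
of edges of length about $\Delta/n$ at scale $\Delta$ (see~\cite{Bar,MN10}),
and is needed when $k$ is close to $n$.

\subsection{Ramsey spanning trees and monotone costs}

The first application is the optimal form of the theorem of~\cite{ACEFN}.

\begin{corollary}\label{cor:ramsey}
For every $k\ge1$ there are a spanning tree $T$ of $G$ and a set $S\subseteq
V$ with $|S|\ge n^{1-1/k}$ such that $d_T\le Ck\,d_G$ on $S\times V$. There is
also a family of $O(kn^{1/k})$ spanning trees such that every $x\in V$
satisfies $d_T(x,\cdot)\le 2Ck\,d_G(x,\cdot)$ for some $T$ in the family.
\end{corollary}

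\begin{proof}
The probability in~\eqref{eq:tail} is at least $n^{-1/k}$ for all $k\ge1$,
since it equals $1$ when $k\ge n$. Averaging gives the first assertion. In the
same way, given any set of vertices, some tree has maximum gradient at most
$2Ck$ on an $n^{-1/(2k)}$ fraction of that set. A greedy choice therefore
serves all vertices with at most $1+n^{1/(2k)}\log n\le1+2kn^{1/k}$ trees.
\end{proof}

The reduction for monotone clustering in~\cite{MN10} carries over as well.
Suppose that the cost of a solution is a sum over $x\in V$ of non-negative
terms, each monotone and homogeneous of degree one in the distances from $x$.
Replacing $d_G$ by $d_T$ multiplies the term of $x$ by a factor between $1$
and $|\nabla f(x)|_\infty$. So all connections can be confined to one random
spanning tree, chosen without knowledge of the costs, at an expected loss of
$O((\log n)^2)$. For costs of degree $p>1$ the relevant quantity is
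$\E[|\nabla f(x)|_\infty^p]$. By~\eqref{eq:tail},
\begin{equation}\label{eq:weak}
\Pr\left[|\nabla f(x)|_\infty>Ck\right]\le\frac{\log(n/k)}{k}
\qquad(1\le k\le n),
\end{equation}
so this moment is $O_p(n^{p-1})$. This matches the lower bound for cycles
in~\cite[Section~4]{MN10}.

\section{Proof of the upper bounds in Theorem~\ref{thm:main}}\label{sec:upper}

If $Y\subseteq V$ induces a connected subgraph $G[Y]$, we write $d_Y$ for the
shortest-path metric of $G[Y]$ and $B_Y(x,s)$ for its closed balls. If $x\in
Y'\subseteq Y$ then $B_{Y'}(x,s)\subseteq B_Y(x,s)$, with equality when
$B_Y(x,s)\subseteq Y'$. A set $W$ {\em splits} a set $S$ if both $S\cap W$ and
$S\setminus W$ are nonempty. We make no attempt to optimize constants.

\subsection{Clusters and petals}

A {\em cluster} is a triple $(Y,r,P)$ in which $G[Y]$ is connected, $r\in Y$
is the {\em root}, and the {\em highway} $P$ is a shortest path of $G[Y]$
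starting at $r$, possibly with no edges. We often denote the cluster by $Y$.
Let $w'=w/2$ on the edges of $P$ and $w'=w$ on the other edges of $G[Y]$. The
{\em height} $h(z)=h_Y(z)$ is the $w'$-distance from $r$ to $z$ in $G[Y]$. It
is $1$-Lipschitz with respect to $d_Y$, and
\begin{equation}\label{eq:height}
d_Y(r,z)\le2h(z),\qquad\text{with equality for }z\in P.
\end{equation}
In particular $P$ is also a $w'$-shortest path. Put
$$
\beta_Y=\sqrt{|Y|/n}\qquad\text{and}\qquad K_Y=4+\beta_Y\le5.
$$
A spanning tree $T$ of $G[Y]$ is {\em admissible} if it contains $P$ and
$d_T(r,z)\le K_Yh(z)$ for all $z\in Y$.

We next specify the edges that will not be cut at a scale $\Delta>0$. Let
$\kappa=10^{-10}$ and $\delta=10^{-6}$, and for $u\in Y$ set
\begin{equation}\label{eq:sigma}
\sigma(u)=\frac{\kappa\Delta}
{\left(1+h(u)/\Delta\right)^2\sqrt{n\,|B_Y(u,\Delta/1000)|}}.
\end{equation}
An edge $uv$ of $G[Y]$ is {\em $\Delta$-short} if
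$w(uv)\le\min\{\sigma(u),\sigma(v)\}$. If $A\subseteq Y$ has $d_Y$-diameter at
most $\Delta/1000$, then the ball in~\eqref{eq:sigma} contains $A$ for every
$u\in A$. Hence
\begin{equation}\label{eq:sumsigma}
\sum_{u\in A}\left(1+h(u)/\Delta\right)^2\sigma(u)\le\kappa\beta_Y\Delta.
\end{equation}
For a path $\gamma$, let $F(\gamma)$ be the total $w$-length of its
$\Delta$-short edges.

\begin{lemma}\label{lem:short}
Let $\gamma=(u_0,\ldots,u_m)$ be a simple path in $G[Y]$ whose initial
segments $\gamma_i=(u_0,\ldots,u_i)$ all satisfy $w'(\gamma_i)\le
h(u_i)+2F(\gamma_i)$. Then $F(\gamma)\le\delta\beta_Y\Delta$.
\end{lemma}

\begin{proof}
Rescale so that $\Delta=1$, and use induction on $m$. For $i<m$ we have
$F(\gamma_i)\le\delta$, so $w(\gamma_i)\le2w'(\gamma_i)\le2(1+h(u_i))$. For an
integer $l\ge0$, the vertices $u_i$ with $i<m$ and $l\le1000\,w(\gamma_i)<l+1$
form a set of diameter at most $1/1000$, on which $1+h\ge\max\{1,l/2000\}$.
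By~\eqref{eq:sumsigma},
\[
F(\gamma)\le\sum_{i<m}\sigma(u_i)\le
\kappa\beta_Y\sum_{l\ge0}\frac1{\max\{1,l/2000\}^2}
\le4001\kappa\beta_Y\le\delta\beta_Y.\qedhere
\]
\end{proof}

The next lemma is a version of the petal construction of~\cite{AN} that
respects short edges. The term $\beta_Y$ in $K_Y$ absorbs the resulting
errors.

\begin{lemma}\label{lem:petal}
Let $(Y,r,P)$ be a cluster and let $t\in Y\setminus\{r\}$. There is a function
$g:Y\to[0,\infty)$ that vanishes at $t$, is $4$-Lipschitz with respect to
$d_Y$, and is constant on every $h(t)$-short edge, such that for each
$\eta\in[0,h(t)/8]$ the set $W=\{g\le\eta\}$ has the following properties.
\begin{enumerate}
\item We have $h\ge\frac34h(t)$ on $W$, and $(Y\setminus W,r,P\setminus W)$ is
a cluster whose height function is the restriction of $h$.
\item With a suitable root and highway, $W$ is a cluster, and $h_W\le
h-\frac12h(t)$ on $W$.
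\item There is an edge $e$ whose union with any admissible trees of
$Y\setminus W$ and $W$ is an admissible tree of $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $h(t)=1$, and take $\Delta=1$. Let $Q$ be a $w'$-shortest path
from $r$ to $t$, and let $Z=\{u\in Y:\ d_Y(u,Q)\le1/4000\}$. Since $w(Q)\le2$,
the set $Z$ is covered by $4001$ sets of diameter at most $1/1000$. So
$\sum_{u\in Z}\sigma(u)\le\delta$ by~\eqref{eq:sumsigma}.

Call a short edge {\em free} if it has no endpoint in $Z$. Give an oriented
edge $(u,v)$ the cost $\pi(u,v)=0$ if it is free, and
$$
\pi(u,v)=w'(uv)+h(u)-h(v)\in[0,2w(uv)]
$$
otherwise. Define
$$
g_0(z)=\min\left\{1-h(q)+2\pi(\gamma):\ q\in Q,\ \gamma\text{ a path from $q$
to $z$ in }G[Y]\right\}.
$$
Then $g_0\ge0$, $g_0(t)=0$, and $g_0$ is $4$-Lipschitz and constant on free
edges. To deal with the other short edges, let $I$ be the union over $u\in Z$
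of the intervals $[g_0(u)-4\sigma(u),g_0(u)+4\sigma(u)]$, and let $g(z)$ be
the Lebesgue measure of $[0,g_0(z)]\setminus I$. This function vanishes at
$t$, is $4$-Lipschitz, and is constant on all short edges. Since $I$ has
measure at most $8\delta$, for $\eta\in[0,1/8]$ we have
$$
W=\{g\le\eta\}=\{g_0\le1-s\}\qquad\text{for some }s\in[0.87,1].
$$

Every $z\in W$ thus has a {\em witness}: a simple path $\gamma$ from some
$q\in Q$ to $z$ with $2\pi(\gamma)\le h(q)-s$. Note that $s\le h(q)\le1$.
Initial segments of witnesses are witnesses, so $\gamma$ lies in $W$. Let
$F_0(\gamma)\le F(\gamma)$ be the total length of the free edges of $\gamma$.
Summing the costs along $\gamma$ gives
$w'(\gamma)+h(q)-h(z)\le\pi(\gamma)+2F_0(\gamma)$, and therefore
\begin{equation}\label{eq:witness}
w'(\gamma)\le h(z)-\frac{s+h(q)}2+2F_0(\gamma).
\end{equation}
This holds for all initial segments of $\gamma$ too, so
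$F_0(\gamma)\le\delta\beta_Y$ by Lemma~\ref{lem:short}. If $F_0(\gamma)>0$
then $\gamma$ leaves $Z$, and so $w'(\gamma)\ge1/8000$. In all cases
$w'(\gamma)\ge2F_0(\gamma)$, and~\eqref{eq:witness} gives $h(z)\ge s$. In
particular $r\notin W$.

All edges of a $w'$-shortest path leaving $r$ have zero cost, so such a path
stays in $W$ once it has entered. Hence $P\cap W$ and $Q\cap W$ are final
segments of $P$ and $Q$, and a $w'$-shortest path from $r$ to a vertex outside
$W$ avoids $W$. This proves the first assertion. The graph $G[W]$ is
connected, because witnesses join its vertices to $Q\cap W$. For the remaining
assertions there are two cases. In each of them $T$ denotes the union of $e$
with admissible trees of $Y\setminus W$ and $W$, and $z\in W$ has a witness
$\gamma$ starting at $q$. Vertices outside $W$ need no attention, since
$K_{Y\setminus W}\le K_Y$.

\medskip\noindent{\em Case 1: $P\cap W=\emptyset$.}
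Let $e=vr_W$ be the edge by which $Q$ enters $W$. Give $W$ the root $r_W$ and
the highway $Q\cap W$. This is a shortest path of $G[W]$, because $w'=w$
there. Put
$$
a=\frac{s+h(r_W)}2\ge s\qquad\text{and}\qquad
\Lambda=\frac{h(q)-h(r_W)}2+w'(\gamma).
$$
Following the new highway to $q$ and then $\gamma$ shows that
$h_W(z)\le\Lambda$. By~\eqref{eq:witness}, $a+\Lambda\le h(z)+2F_0(\gamma)$,
which gives the second assertion. The tree $T$ contains $P$. Since $v\notin W$
we have $h(v)<s$, and $w(e)=h(r_W)-h(v)$. Thus
$$
d_T(r,z)\le K_{Y\setminus W}h(v)+h(r_W)-h(v)+K_W\Lambda
\le K_{Y\setminus W}\,a+K_W\Lambda.
$$
If $F_0(\gamma)=0$, this is at most $K_Yh(z)$. Otherwise
$\min\{a,\Lambda\}\ge1/8000$. One of $W$ and $Y\setminus W$ has at most
$|Y|/2$ vertices, so its constant is at most $K_Y-\beta_Y/4$. Hence
$$
d_T(r,z)\le K_Y(a+\Lambda)-\frac{\beta_Y}{32000}
\le K_Yh(z)+10\delta\beta_Y-\frac{\beta_Y}{32000}\le K_Yh(z).
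$$

\medskip\noindent{\em Case 2: $P\cap W\ne\emptyset$.}
Let $e$ be the edge by which $P$ enters $W$, and $r_W$ its endpoint in $W$.
Give $W$ the root $r_W$ and the highway $P\cap W$, so that $w'$ is unchanged
on $G[W]$. Let $\gamma^*$ be a witness of $r_W$, starting at $q^*$, and let
$p$ be its first vertex on $P$. Since $p\in W$ we have $h(r_W)\le h(p)$. The
part of $\gamma^*$ before $p$ uses no edge of $P$, so by~\eqref{eq:height},
$$
2h(r_W)\le2h(p)=d_Y(r,p)\le2h(q^*)+w'(\gamma^*).
$$
Inserting this in~\eqref{eq:witness} for $\gamma^*$ yields $w'(\gamma^*)\le
1-s+4\delta$, and hence $2h(r_W)\le2.2$. We can walk inside $W$ from $r_W$
back to $q^*$, along $Q$ to $q$, and along $\gamma$ to $z$. Therefore
$$
h_W(z)\le(1-s+4\delta)+(1-s)+(h(z)-s+2\delta)\le h(z)-0.6.
$$
Finally $T$ contains $P$, so $d_T(r,z)\le2h(r_W)+K_Y(h(z)-0.6)\le K_Yh(z)$.
\end{proof}

\subsection{The random construction}

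Fix a finite measure $\mu$ that gives positive mass to every vertex. For
Theorem~\ref{thm:main} it will be the counting measure. We describe a {\em
round}, which takes a cluster $(X,r,P)$ with height function $h$ and
partitions $X\setminus\{r\}$ into clusters, the {\em children} of $X$. The
children are removed one at a time using Lemma~\ref{lem:petal}, so the
remainder $Y$ is always a cluster with height function $h$. For $z\in
Y\setminus\{r\}$ put
$$
N(z)=\mu\left(\{u\in X:\ h(u)\le3h(z)\}\right),\quad
\core_Y(z)=B_Y\left(z,\frac{h(z)}{200}\right),\quad
\ell_Y(z)=\log\frac{N(z)}{\mu(\core_Y(z))}.
$$
The number $N(z)$ is fixed during the round, so $\ell_Y(z)\ge0$ can only grow
as $Y$ shrinks. Call $z$ {\em heavy} in $Y$ if $\ell_Y(z)<\log2$, and {\em
light} otherwise. Then
\begin{equation}\label{eq:heavy}
y,z\text{ heavy in $Y$ and }h(y)\le h(z)\le2h(y)
\quad\Longrightarrow\quad\core_Y(y)\cap\core_Y(z)\ne\emptyset.
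\end{equation}
Indeed, both cores lie in the set that defines $N(y)$, and each has more than
half of its mass.

\medskip\noindent{\bf Step $0$: hubs.}
This step is used only to define $\rho$, and it is independent of the other
steps. We set $Y_0=X$. For $j\in\Z$ and $\Delta=2^j$, let $\psi_j(z)$ be the
$w'$-distance from $r$ to $z$ in $G[X]$ after the $\Delta$-short edges have
been given length zero. This function is $1$-Lipschitz and $\psi_j\le h$.
Lemma~\ref{lem:short} applies to a simple path realizing $\psi_j(z)$, and
gives $h\le\psi_j+\delta\Delta$. Let $J_j$ be the convex hull of the values of
$\psi_j$ on the cores of the heavy vertices of $X$ with height in
$[0.9\Delta,1.8\Delta)$. By~\eqref{eq:heavy} its length is less than
$\Delta/4$. Choose $R_j$ uniformly in $[\Delta,1.5\Delta]\setminus J_j$, and
define the {\em hub} $U_j(X)=\{\psi_j\le R_j\}$. Thus
\begin{equation}\label{eq:hub}
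\{z\in X:\ h(z)\le2^j\}\subseteq U_j(X)\subseteq
\{z\in X:\ h(z)\le1.6\cdot2^j\}.
\end{equation}

\medskip\noindent{\bf Steps $1,2,\ldots$: petals.}
Draw $\zeta$ once for the round, with $\zeta-2$ exponentially distributed with
mean $1$. Define
$$
\lambda_Y(z)=\begin{cases}\zeta&\text{if $z$ is heavy in $Y$,}\\
8(\zeta+\ell_Y(z))&\text{if $z$ is light in $Y$.}\end{cases}
$$
In both cases $\lambda_Y(z)\ge2\ell_Y(z)$. Start with $Y_1=X$. As long as
$Y_i\ne\{r\}$, let the {\em target} $t_i$ minimize $\lambda_{Y_i}(z)/h(z)^3$
over $z\in Y_i\setminus\{r\}$, and write $\lambda_i=\lambda_{Y_i}(t_i)$. Let
$g_i$ be the function that Lemma~\ref{lem:petal} gives for $Y_i$ and $t_i$.
Draw $\xi_i\in[0,1]$ with density proportional to $e^{-\lambda_i\xi}$, and set
$$
W_i=\left\{z\in Y_i:\ g_i(z)\le\frac{1+\xi_i}{16}\,h(t_i)\right\},
\qquad Y_{i+1}=Y_i\setminus W_i.
$$
Since $g_i$ is $4$-Lipschitz,
\begin{equation}\label{eq:contains}
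W_i\supseteq B_{Y_i}(t_i,h(t_i)/64)\supseteq\core_{Y_i}(t_i).
\end{equation}

We record what the choice of $t_i$ means for a vertex $x\in
Y_i\setminus\{r\}$. Write $\theta_i=h(t_i)/h(x)$. Then
\begin{equation}\label{eq:select}
\zeta\le\lambda_i\le\theta_i^3\lambda_{Y_i}(x),
\qquad\text{and hence}\qquad
\theta_i^{-3}\le8+\frac{8\ell_{Y_i}(x)}{\zeta}\le8+4\ell_{Y_i}(x).
\end{equation}
Also, by the first assertion of Lemma~\ref{lem:petal},
\begin{equation}\label{eq:miss}
\theta_i\ge2\quad\Longrightarrow\quad W_i\cap\core_{Y_i}(x)=\emptyset.
\end{equation}

\medskip\noindent{\bf The tree and the ultrametric.}
Run a round on $V$, with any root and a one-vertex highway, and recurse on the
children with fresh randomness. All ties are broken by a fixed rule. From now
on the letter $X$ is reserved for the clusters on which a round is run. Each
vertex is the root of exactly one of them. Let $T$ consist of the edges $e$
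supplied by Lemma~\ref{lem:petal} in all the petal steps. By induction, $T$
restricts to an admissible tree of every $X$. In particular $T$ is a spanning
tree of $G$, and by~\eqref{eq:hub} the $d_T$-diameter of $U_j(X)$ is at most
$16\cdot2^j$.

The {\em $j$-home} of a vertex $z$ is the largest $X$ with $z\in U_j(X)$. It
exists because a root belongs to all hubs of its cluster. It is $V$ for large
$j$, and it is the cluster rooted at $z$ for very negative $j$. For $y\ne z$
let $\rho(y,z)=2^{j+5}$, where $j$ is the largest index for which $y$ and $z$
have different $j$-homes. Having the same $j$-home is an equivalence relation,
so $\rho$ is an ultrametric. Since $y$ and $z$ share their $(j+1)$-home,
$d_T(y,z)\le\rho(y,z)$.

We say that step $i\ge0$ of a round {\em cuts $x$ at radius $s$} if $x\in
Y_i\setminus\{r\}$ and the ball $B_{Y_i}(x,s)$ is split by $W_i$, or by one of
the hubs when $i=0$. The step {\em $\e$-cuts} $x$ if this happens with $s=\e
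h(x)$.

\begin{lemma}\label{lem:rho}
Let $V=X_0\supset\cdots\supset X_L$ be the clusters containing $x$, and write
$H_l=h_{X_l}(x)$, so that $H_L=0$. Let $y\ne x$, $d=d_G(x,y)$ and $0\le\tau\le
L$. If no step in the rounds of $X_0,\ldots,X_{\tau-1}$ cuts $x$ at radius
$d$, then $\rho(x,y)\le32(H_\tau+d)$.
\end{lemma}

\begin{proof}
By induction over the steps, $B_V(x,d)\subseteq X_\tau$, and no hub of
$X_0,\ldots,X_{\tau-1}$ splits this ball. In particular $h_{X_\tau}(y)\le
H_\tau+d$. If $2^j\ge H_\tau+d$ then $x,y\in U_j(X_\tau)$ by~\eqref{eq:hub},
and so $x$ and $y$ have the same $j$-home.
\end{proof}

Because short edges are never cut, a vertex is safe once its core has few
points.

\begin{lemma}\label{lem:safe}
Let $\mu$ be the counting measure and $0<\e\le2^{-10}$. If step $i$ of a round
$\e$-cuts $x$, then $|\core_{Y_i}(x)|\ge n\,(10^{13}\e n)^{-4}$.
\end{lemma}

\begin{proof}
Write $Y=Y_i$, $H=h(x)$ and $|\core_Y(x)|=pn$. Let $\Delta=h(t_i)$ if $i\ge1$.
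If $i=0$, let $\Delta=2^j$, where $U_j(X)$ is a hub that splits the ball. Put
$\theta=\Delta/H$. We claim that $\theta<2$ and $\theta^{-3}\le16p^{-1/4}$.
For $i=0$ this holds because~\eqref{eq:hub} forces $0.9\Delta\le H<1.8\Delta$.
For $i\ge1$ it follows from~\eqref{eq:miss} and~\eqref{eq:select}, since
$8+4\ell\le16e^{\ell/4}$ and $\ell_Y(x)\le\log(1/p)$.

The ball $B_Y(x,\e H)$ is connected by edges of length at most $\e H$. One of
them is split, so it is not $\Delta$-short. Thus $\sigma(u)<\e H$ for some $u$
in the ball. Now $1+h(u)/\Delta\le4/\theta$ and
$B_Y(u,\Delta/1000)\subseteq\core_Y(x)$. By~\eqref{eq:sigma},
\[
\e>\frac{\kappa\theta^3}{16n\sqrt p}\ge\frac{\kappa}{256\,n\,p^{1/4}}
\ge\frac{10^{-13}}{n\,p^{1/4}}.\qedhere
\]
\end{proof}

\subsection{Analysis of one round}

Fix a vertex $x$ and a threshold $0<\mu_0\le\mu(V)$. Write
$M=\log(\mu(V)/\mu_0)$ and $\nu(\cdot)=\max\{\mu(\cdot),\mu_0\}$. Step $i$ of
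a round is {\em active} if $x\in Y_i\setminus\{r\}$ and
$\mu(\core_{Y_i}(x))\ge\mu_0$. A cluster $X\ni x$ is active if step $0$ of its
round is. The core of $x$ only shrinks, both within a round and on passing to
a child. So once $x$ has met an inactive step, it meets no further active
ones. Define
$$
\Phi(X)=M+\int_0^1\log\frac{\nu\left(B_X(x,16s\,h_X(x))\right)}{\mu_0}\,ds
$$
if $X$ is active, and $\Phi(X)=0$ otherwise. Then $0\le\Phi\le2M$, and $\Phi$
does not increase on passing to the child that contains $x$. The following
estimate is the main step of the proof.

\begin{proposition}\label{prop:round}
There is an absolute constant $C_1$ with the following property. Let $X$ be an
active cluster and $0<\e\le2^{-10}$. In the round of $X$, let $X'$ be the
child containing $x$, let $D=\Phi(X)-\Phi(X')$, and let $\A$ be the event that
no active step $\e$-cuts $x$. Then
$$
\E\left[\one_\A\,e^{C_1\e D}\right]\ge1.
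$$
\end{proposition}

\begin{proof}
Write $H=h(x)$ and $S=B_X(x,\e H)\subseteq\core_X(x)$. As long as $S\subseteq
Y_i$ we have $S=B_{Y_i}(x,\e H)$. By~\eqref{eq:hub}, the only hub that can
split $S$ is the one with $0.9\cdot2^j\le H<1.8\cdot2^j$.

Suppose first that $x$ is heavy in $X$. Then $\psi_j(S)\subseteq J_j$, so this
hub does not split $S$ either. Steps with $\theta_i\ge2$ leave the core of $x$
unchanged, so $x$ is still heavy at the first step with $\theta_i<2$. At that
step~\eqref{eq:select} gives $\zeta\le\lambda_i\le\theta_i^3\zeta<8\zeta$.
Hence $t_i$ is heavy and $\theta_i\ge1$. By~\eqref{eq:heavy}
and~\eqref{eq:contains},
$$
S\subseteq\core_{Y_i}(x)\subseteq B_{Y_i}(t_i,3h(t_i)/200)\subseteq W_i.
$$
So $\A$ always holds, and we are done because $D\ge0$.

Suppose now that $x$ is light in $X$. Let $\A_0$ be the event that no hub
splits $S$. The set $\psi_j(S)$ lies in an interval of length $2\e H$, so
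$\Pr[\A_0]\ge1-15\e\ge e^{-30\e}$. Let $m\ge1$ be the first index for which
either $W_m\cap S\ne\emptyset$ or $\mu(\core_{Y_{m+1}}(x))<\mu_0$. Let $\A_1$
be the event that $W_m$ does not split $S$. Then $\A_0\cap\A_1\subseteq\A$.
Put
$$
\theta=\theta_m,\qquad\ell=\ell_{Y_m}(x),\qquad
\ell^*=\log\frac{N(x)}{\nu(S)},\qquad\theta_*=(16\ell)^{-1/3}.
$$
The number $\ell^*$ is not random, and
$\log2\le\ell_{Y_i}(x)\le\ell\le\ell^*\le M$ for $i\le m$. The set $W_m$ meets
the core of $x$, so $\theta<2$. By~\eqref{eq:select} we have
$\theta_i\ge\theta_*$ for $1\le i\le m$, and therefore
\begin{equation}\label{eq:thetastar}
1\le\frac1{\theta_*}=16\ell\theta_*^2\le16\,\theta\ell.
\end{equation}

\medskip\noindent{\em The drop of the potential.}
We claim that on $\A_1$,
\begin{equation}\label{eq:drop}
\theta\ell\le12800\,D\qquad\text{and}\qquad\theta\e\ell^*\le64\,D.
\end{equation}
If $X'$ is inactive then $D\ge M$, and this is clear. Otherwise $X'=W_m$, and
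Lemma~\ref{lem:petal} gives $h_{X'}(x)\le\alpha H$ with
$\alpha=1-\theta/4>1/2$. The functions
$$
\varphi(s)=\log\frac{\nu(B_X(x,16sH))}{\mu_0}\qquad\text{and}\qquad
\widetilde\varphi(s)=\log\frac{\nu(B_{X'}(x,16sH))}{\mu_0}
$$
are non-decreasing, and $\widetilde\varphi\le\varphi$. Hence
$$
D\ge\int_0^\alpha\widetilde\varphi+(1-\alpha)\varphi(\alpha)
-\frac1\alpha\int_0^\alpha\widetilde\varphi
=\frac{1-\alpha}\alpha\int_0^\alpha
\left(\varphi(\alpha)-\widetilde\varphi(s)\right)ds,
$$
and the last integrand is non-negative. By~\eqref{eq:height} the ball
$B_X(x,8H)$ contains all vertices of height at most $3H$, so
$\varphi(\alpha)\ge\log(N(x)/\mu_0)$. For $0<c\le1$, restricting the integral
to $s\le c/16$ gives
$$
D\ge\frac{c\,\theta}{64}\log\frac{N(x)}{\nu(B_{X'}(x,cH))}.
$$
For $c=1/200$ the ball on the right lies in $\core_{Y_m}(x)$, and for $c=\e$
it lies in $S$. This proves~\eqref{eq:drop}.

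\medskip\noindent{\em A submartingale.}
Let $b=2^{28}\e^3\ell^*$, and condition on a value $\zeta\ge2+b$. For $1\le
i\le m$, inequality~\eqref{eq:select} gives
$\theta_i^{-3}\le8+2^{-25}\e^{-3}\le2^{-24}\e^{-3}$. Thus
\begin{equation}\label{eq:window}
\theta_i\ge256\e,\qquad\text{that is,}\qquad
\omega_i:=\frac{128\e}{\theta_i}\le\frac12.
\end{equation}
Condition also on steps $1,\ldots,i-1$, and suppose that $m\ge i$. The
function $g_i$ varies by at most $8\e H$ on $S$. So there is a real number $a$
such that $W_i\cap S=\emptyset$ when $\xi_i<a$, and $S\subseteq W_i$ when
$\xi_i\ge a+\omega_i$. Within $[0,1]$, translation by $\omega_i$ multiplies
the density of $\xi_i$ by $e^{-\lambda_i\omega_i}$. Hence
\begin{align*}
\Pr[W_i\cap S=\emptyset]+e^{\lambda_i\omega_i}\Pr[S\subseteq W_i]
&\ge\Pr[\xi_i\le1-\omega_i]
=1-\frac{e^{\lambda_i\omega_i}-1}{e^{\lambda_i}-1}\\
&\ge1-\frac{2\omega_i}{e^{\lambda_i/2}+1}
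\ge\exp\left(-4\omega_ie^{-\lambda_i/2}\right).
\end{align*}
Here we used convexity in the form
$e^{\lambda_i\omega_i}-1\le2\omega_i(e^{\lambda_i/2}-1)$. In other words, each
factor
$$
\exp\left(4\omega_ie^{-\lambda_i/2}\right)
\left(\one_{\{W_i\cap S=\emptyset\}}
+e^{\lambda_i\omega_i}\one_{\{S\subseteq W_i\}}\right)
$$
has conditional expectation at least $1$. Since $m$ is a bounded stopping
time, multiplying these factors gives
\begin{equation}\label{eq:martingale}
\E\left[\one_{\A_1}\exp\left(\lambda_m\omega_m
+4\sum_{i=1}^m\omega_ie^{-\lambda_i/2}\right)\,\middle|\,\zeta\right]\ge1.
\end{equation}

\medskip\noindent{\em Bounding the exponent.}
By~\eqref{eq:select} and $\theta<2$,
$$
\lambda_m\omega_m\le2^{10}\e\theta^2(\zeta+\ell)
\le2^{12}\e\zeta+2^{11}\e\,\theta\ell.
$$
For an integer $l\ge0$, consider the indices $i\le m$ with
$2^l\theta_*\le\theta_i<2^{l+1}\theta_*$. The sets $\core_{Y_i}(t_i)$ are
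disjoint by~\eqref{eq:contains}. They lie in $\{u\in X:\
h(u)\le3\cdot2^l\theta_*H\}$, and the mass of this set is at most $N(t_i)$ for
each such $i$. Since $e^{-\lambda_i/2}\le\mu(\core_{Y_i}(t_i))/N(t_i)$, the
sum of $e^{-\lambda_i/2}$ over these indices is at most $1$. Summing over $l$
and using~\eqref{eq:thetastar},
$$
\sum_{i=1}^m\omega_ie^{-\lambda_i/2}\le\frac{256\e}{\theta_*}
\le2^{12}\e\,\theta\ell.
$$
Together with~\eqref{eq:drop} and~\eqref{eq:martingale}, these bounds give an
absolute constant $C_2$ such that
$$
\E\left[\one_{\A_1}e^{C_2\e D}\,\middle|\,\zeta\right]\ge e^{-2^{12}\e\zeta}
\qquad\text{whenever }\zeta\ge2+b.
$$

The event $\{\zeta\ge2+b\}$ has probability $e^{-b}$, and the conditional mean
of $\zeta$ on it is $b+3$. Let $\A_2=\A_0\cap\A_1\cap\{\zeta\ge2+b\}$. By
Jensen's inequality and the independence of step $0$,
$$
\E\left[\one_{\A_2}e^{C_2\e D}\right]
\ge\exp\left(-30\e-b-2^{12}\e(b+3)\right)\ge\exp\left(-5b-2^{14}\e\right).
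$$
On $\A_2$ we have $b\le2^{20}\e\cdot\theta\e\ell^*$ by~\eqref{eq:window}, and
$\e\le16\e\cdot\theta\ell$ by~\eqref{eq:thetastar}. So~\eqref{eq:drop} shows
that $5b+2^{14}\e\le C_3\e D$ on $\A_2$, for an absolute constant $C_3$. Since
$\A_2\subseteq\A$, the proposition holds with $C_1=C_2+C_3$.
\end{proof}

\subsection{Combining the rounds}

Consider a cluster $X\ni x$. We claim that with probability at least
$e^{-C_1\e\Phi(X)}$, no active step in the rounds of $X$ and its descendants
$\e$-cuts $x$. This is trivial if $X$ is inactive. Otherwise, by induction on
$|X|$ and Proposition~\ref{prop:round}, the probability is at least
$\E[\one_\A e^{-C_1\e\Phi(X')}]\ge e^{-C_1\e\Phi(X)}$. Taking $X=V$, we get
for $0<\e\le2^{-10}$ that
\begin{equation}\label{eq:global}
\Pr\left[\text{no active step $\e$-cuts }x\right]\ge
\left(\frac{\mu_0}{\mu(V)}\right)^{2C_1\e}.
\end{equation}

\begin{proof}[Proof of~\eqref{eq:tail} and~\eqref{eq:means}]
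Let $\mu$ be the counting measure. Given $k\in[1,n]$, take $\mu_0=n(k/n)^4$
and $\e=1/(C_4k)$, where $C_4=\max\{10^{13},8C_1\}$. These parameters enter
only the analysis, and the distribution of $(T,\rho)$ does not depend on them.
By Lemma~\ref{lem:safe}, every step that $\e$-cuts $x$ is active. So
by~\eqref{eq:global}, with probability at least
$(k/n)^{8C_1\e}\ge(k/n)^{1/k}$ no step at all $\e$-cuts $x$. On this event,
for each $y\ne x$ apply Lemma~\ref{lem:rho} with $\tau$ the first index for
which $\e H_\tau<d_G(x,y)$. It gives $\rho(x,y)\le64\,d_G(x,y)/\e$. This
proves~\eqref{eq:tail}, and hence~\eqref{eq:weak}, with the constant $64C_4$.
In particular $|\nabla f(x)|_\infty\le64C_4n$ almost surely, and
$$
\E\left[|\nabla f(x)|_\infty\right]
\le64C_4\left(1+\int_1^n\frac{\log(n/k)}k\,dk\right)
=64C_4\left(1+\frac{(\log n)^2}2\right).
$$

For the second bound in~\eqref{eq:means} take $\mu_0=1$. Then $M=\log n$, and
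every step with $x\in Y_i\setminus\{r\}$ is active. Let $\e_1=2^{-10}/(1+M)$.
For $\e\le\e_1$ we have $\e D\le1$ in Proposition~\ref{prop:round}, so
\begin{equation}\label{eq:linear}
1-\Pr[\A]\le\E\left[e^{C_1\e D}-1\right]\le e^{C_1}\e\,\E[D].
\end{equation}
In the notation of Lemma~\ref{lem:rho}, let $\tau$ be the first $l$ such that
either $H_l<d/\e_1$, or a step in the round of $X_l$ cuts $x$ at radius $d$.
Whenever $H_l\ge d/\e_1$, apply~\eqref{eq:linear} conditionally on $X_l$, with
$\e=d/H_l$. This yields
$$
\E[H_\tau]\le\frac d{\e_1}
+e^{C_1}d\cdot\E\left[\sum_{l<L}\big(\Phi(X_l)-\Phi(X_{l+1})\big)\right]
\le\frac d{\e_1}+2e^{C_1}Md=O(d\log n).
$$
Lemma~\ref{lem:rho} completes the proof.
\end{proof}

\begin{remark}
For a probability measure $\mu$ of full support, taking $\mu_0=\mu(\{x\})$
in~\eqref{eq:global} gives
$$
\Pr\left[|\nabla f(x)|_\infty\le Ck\right]\ge\mu(\{x\})^{1/k}
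\qquad\text{for all $x\in V$ and $k\ge1$.}
$$
Thus selected vertices can be given guarantees that do not depend on $n$.
\end{remark}

\begin{remark}
There are $n-1$ petal steps in total, each consisting of polynomially many
shortest-path computations. By~\eqref{eq:hub}, at most $n$ hubs of each
cluster require a random choice. So, given exact real arithmetic and sampling,
$(T,\rho)$ can be generated in polynomial time.
\end{remark}

\section{A tight lower bound for paths}\label{sec:lower}

We now prove~\eqref{eq:lower}, following the approach of~\cite{BBM}. Since
$|\nabla f(x)|_\infty\ge1$, we may assume that $k\ge16$. Fix an ultrametric
$\rho$ on $\{1,\ldots,n\}$ with $\rho(x,y)\ge|x-y|$, and call $x$ {\em good}
if $|\nabla f(x)|_\infty\le k/16$.

\begin{lemma}\label{lem:path}
An interval of $L$ consecutive vertices contains at most
$\varphi(L)=(k/2)^{1/k}L^{1-1/k}$ good vertices.
\end{lemma}

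\begin{proof}
We use induction on $L$. If $L\le k/2$ then $\varphi(L)\ge L$, so let $L>k/2$.
We claim that the interval contains a run of at least $2L/k$ consecutive
vertices, none of them good. Suppose not. Then successive good vertices are at
distance less than $2L/k+1<4L/k$, and hence at $\rho$-distance less than
$L/4$. By the ultrametric inequality, the first and last good vertices are
also at $\rho$-distance less than $L/4$. But their distance on the path
exceeds $L-1-4L/k>L/4$, a contradiction.

Deleting such a run leaves two intervals, possibly empty, with at most
$(1-2/k)L$ vertices in total. By the inductive hypothesis and the concavity of
$\varphi$, the number of good vertices is at most
\[
2\varphi\left(\frac{(1-2/k)L}2\right)
=2^{1/k}\left(1-\frac2k\right)^{1-1/k}\varphi(L)\le\varphi(L).\qedhere
\]
\end{proof}

With $L=n$, Lemma~\ref{lem:path} shows that for every $\rho$ the fraction of
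good vertices is at most $(k/(2n))^{1/k}$. If $\rho$ is random, some vertex is
therefore good with at most this probability. This proves~\eqref{eq:lower},
and with it Theorem~\ref{thm:main}.\qed

\end{document}
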